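\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Abn}{\operatorname{Abn}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}
\newtheorem{corol}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Abnormal extremals filling open sets]{Abnormal extremals filling open sets in nilpotent Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the Sard conjecture for Carnot groups. In every free nilpotent Lie
group of step at least $3$ and large rank, the abnormal extremals starting from
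the identity fill an open set. We also construct a nonfree Carnot group of step
$3$ in which they fill the whole group. The bound on the step is optimal in
both results.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal D$ be a bracket generating distribution on a manifold $M$, and
fix a point of $M$. The \emph{end-point mapping} sends a curve tangent to
$\mathcal D$ and starting from this point to its final point. Its critical
points are the \emph{abnormal extremals}, and its critical values form the
\emph{abnormal set}. The Sard conjecture states that the abnormal set has
measure zero, see \cite[Section 10.2]{Mont}. Agrachev \cite[Problem III]{Agr}
asked whether it is at least different from $M$.

For smooth distributions the conjecture was recently disproved by Lerario,
Rizzi and Tiberio \cite{LRT2}, and an equiregular counterexample was then given
by Wang and Zelenko \cite{WZ}. In both examples the abnormal set is the whole
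manifold. Both are built from infinitely many bump functions and are not
analytic. The case of analytic distributions, and in particular of Carnot
groups, is left open in \cite{LRT2}. For Carnot groups the known results are
positive. The conjecture holds in step at most $2$ \cite{AGL,LMOPV}, in rank $2$
and step $4$ and in rank $3$ and step $3$ \cite{BV}, in filiform groups
\cite{BNV}, and in metabelian groups of rank $2$ \cite{LLNPR}. It also holds
when the controls are restricted to suitable classes of piecewise analytic
functions \cite{LRT1}. In this paper we show that it fails for Carnot groups,
and that it does so in every step in which it was not known to hold.

\medskip

Let us state the results. Let $G$ be a Carnot group with Lie algebra $\g$ and
first layer $E$, and let $\Abn(G)$ be its abnormal set at the identity. For
$\la\in\g^*$ and $\xi\in E$, consider the polynomial and the variety
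\begin{equation}\label{polin}
 P^\la_\xi(g)=\la(\Ad_g\xi),\qquad
 Z_\la=\{g\in G: P^\la_\xi(g)=0\text{ for all }\xi\in E\}.
\end{equation}
The main theorem of Le Donne, Leonardi, Monti and Vittone \cite{LLMV1} says
that, in a free nilpotent group, the abnormal extremals are the horizontal
curves lying in one of the proper algebraic varieties $Z_\la$, $\la\neq0$.
This was extended to all Carnot groups in \cite{LLMV2}. The variety depends on
the curve. A natural strengthening, called the algebraic Sard property in
\cite{LMOPV}, is that a single proper variety contains all abnormal extremals
from the identity. It holds in all free groups of step $2$, see \cite{LMOPV}.
Our first theorem settles every other step.

\begin{teo}\label{main1}
For every $s\geq3$ there is an integer $r(s)$ with the following property. If
$G$ is the free nilpotent Lie group of step $s$ and rank $r\geq r(s)$, then
$\Abn(G)$ has nonempty interior.
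\end{teo}

Outside the free case we can reach every point.

\begin{teo}\label{main2}
There exists a Carnot group $G$ of step $3$ such that $\Abn(G)=G$. In other
words, the end-point mapping of $G$ has no regular values.
\end{teo}

Both proofs start from a polynomial $1$-form on $\R^5$ whose integral has
closed critical curves with every real critical value, see Proposition
\ref{kupka}. These curves follow a logarithmic spiral and choose one of two
branches at each half turn. Producing an interval of critical values from
infinitely many binary choices is the idea of Kupka's counterexample to Sard's
theorem \cite{Kup}. It was brought to end-point mappings in \cite{LRT2}, and we
use the same cubic nonlinearity. Spiraling abnormal extremals appear in
\cite{BV,Hak}. Here the spiral replaces the bump functions: it crosses one fixed
algebraic branching locus infinitely many times.

It remains to fill all the coordinates of a group. In Section \ref{REL} we find
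covectors $\la$ for which the $P^\la_\xi$ are the only polynomials of degree
less than $s$ vanishing on the corresponding extremals. In Section \ref{FREE}
we use the spiral to construct a smooth family of end-points and covectors
with more than $\dim G$ parameters. We then show that such a family projects
onto an open set once enough generators are added. Theorem \ref{main2} is
proved in Section \ref{STRAT}, which is independent of Sections \ref{REL} and
\ref{FREE}.

\medskip

Some questions are not answered here. The ranks we obtain are large, and we
have not estimated them. We do not know whether the conjecture fails in Carnot
groups of rank $2$, nor whether $\Abn(G)=G$ can hold in a free group. Our
results say nothing against the Sard conjecture for \emph{length minimizing}
extremals, which is true in step $3$ by \cite{LMOPV}.

\section{Abnormal extremals and characteristic curves}

We collect here the facts on nilpotent groups that we need. All curves are
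Lipschitz, and curves of finite length are reparametrized when necessary. The
following theorem is proved in \cite{LLMV1,LLMV2}; the intrinsic form
\eqref{polin} of the polynomials is taken from \cite{LMOPV}.

\begin{teo}\label{crit}
A horizontal curve starting from the identity of a Carnot group is an abnormal
extremal if and only if it is contained in $Z_\la$ for some $\la\neq0$.
\end{teo}

We denote by $H_\la$ the set of end-points of horizontal curves that start from
the identity $1$ and stay in $Z_\la$. If $X_\xi$ is the left-invariant vector
field determined by $\xi\in E$, then
\begin{equation}\label{der}
 X_{\xi'}P^\la_\xi(g)=\la(\Ad_g[\xi',\xi]).
\end{equation}

Let $G=F_s(E)$ be the free nilpotent group of step $s$ with first layer $E$. A
curve $\ga$ in $E$ determines the horizontal curve from $1$ with control
$\dot\ga$. Its end-point $S(\ga)\in G$ is the \emph{signature} of $\ga$. Every
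point of $G$ is a signature, and $S$ turns concatenation and reversal of curves
into product and inverse. The degree of a polynomial on $G$ always means its
homogeneous degree. For $k\leq s$, the iterated integrals of $\ga$ of length at
most $k$, seen as functions of $S(\ga)$, form a basis of the polynomials of
degree at most $k$. A product of iterated integrals is a linear combination of
iterated integrals. See \cite{Reu} for these facts.

We also use Yamabe's theorem \cite{Yam}: an arcwise connected subgroup of a Lie
group is a connected Lie subgroup. In a simply connected nilpotent group, such a
subgroup is closed and is the exponential of its Lie algebra.

\begin{defi}
Let $\al$ be a $1$-form on $E$. The \emph{force} of $\al$ along a curve $\ga$
is the covector $d\al(\dot\ga,\cdot)$. The curve is \emph{characteristic} for
$\al$ if the force vanishes almost everywhere.
\end{defi}

Suppose that $\al$ has polynomial coefficients of degree at most $s-1$, and that
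$\al(0)=0$. For curves starting from $0$, the integral $\int_\ga\al$ is a
polynomial function of $S(\ga)$. Let $\la_\al\in\g^*$ be its differential at $1$.

\begin{lemma}\label{forms}
For $\la=\la_\al$ and every curve $\ga$ from $0$ we have
\[
 P^\la_\xi(S(\ga))=\int d\al(\dot\ga,\xi)\,dt .
\]
Hence $X_{\xi'}P^\la_\xi=d\al(\xi',\xi)$, and $\la\neq0$ if $d\al\neq0$. The set
$H_\la$ consists of the signatures of the characteristic curves from $0$.
\end{lemma}

\begin{proof}
Follow $\ga$, then the segment $\eps\xi$, then the translate $\ga+\eps\xi$
backwards. This curve has signature $\exp(\eps\Ad_{S(\ga)}\xi)$. The derivative
at $\eps=0$ of the integral of $\al$ over it is
$\al_{\ga(1)}(\xi)-\int_\ga\partial_\xi\al$. As $\al(0)=0$, this equals
$\int d\al(\dot\ga,\xi)\,dt$.
\end{proof}

\section{Closed characteristic curves with prescribed integral}

In this section we construct the form on which both theorems rest. The condition
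on signatures in the next statement will give us families of end-points that
are smooth, although the underlying curves are not continuous in the parameter.

\begin{prop}\label{kupka}
There is a $1$-form $\kappa$ on $\R^5$, with polynomial coefficients of degree
at most $4$ and $\kappa(0)=0$, that has the following property. For every
$D\geq5$ there are an element $Z$ of the Lie algebra of $F_D(\R^5)$ and closed
characteristic curves $c_\tau$, $\tau\in\R$, based at $0$, such that
\[
 \int_{c_\tau}\kappa=\tau\qquad\text{and}\qquad S(c_\tau)=\exp(\tau Z).
\]
\end{prop}

\begin{proof}
Use coordinates $(w_1,w_2,v,p,f)$ and define $c>0$ by $e^{5c\pi/2}=2$. Let
\begin{gather*}
 R=w_1^2+w_2^2,\qquad \sigma=w_1dw_2-w_2dw_1,\qquad \ell=2(w_1-1)-cw_2,\\
 \kappa_0=\Big(w_2^2v-\frac{v^3}{3}\Big)\sigma+p\,(dR-c\sigma),\qquad
 \kappa=\kappa_0+f^2\ell\,dp .
\end{gather*}

\emph{Step 1: spirals.} On $\{f=0\}$ we have $d\kappa=d\kappa_0$. Let $\varphi$
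be the polar angle of $w$. Then $\kappa_0=h\,d\varphi+p\,dR$, where
\[
 h=R\Big(Rv\sin^2\varphi-\frac{v^3}3-cp\Big).
\]
A curve in $\{f=0\}$ parametrized by $\varphi$ is characteristic if and only if
$h_v=0$, $R'=-h_p$ and $p'=h_R$. These equations amount to
\[
 v^2=w_2^2,\qquad R'=cR,\qquad (Rp)'=\tfrac53Rv^3 .
\]
For $\eps\in\{-1,1\}^{\mathbb N}$, define a solution $\ga_\eps$ on
$-\infty<\varphi\leq0$ by
\begin{gather*}
 R=e^{c\varphi},\qquad p=\frac{5}{3R}\int_{-\infty}^\varphi Rv^3,\\
 v=\eps_n|w_2|\quad\text{for }-(n+1)\pi\leq\varphi\leq-n\pi,\quad n\geq0.
\end{gather*}
The curve and its derivative are $O(e^{c\varphi/2})$, uniformly in $\eps$. Thus
$\ga_\eps$ has finite length and starts from $0$, and $S(\ga_\eps)$ is
continuous in $\eps$ by dominated convergence. The curve ends at
$(1,0,0,p(\eps),0)$, and
\begin{equation}\label{digits}
 p(\eps)=C\sum_{n\geq0}\eps_n2^{-n},\qquad
 \int_{\ga_\eps}\kappa=\frac23\int_{-\infty}^0Rv^3=\frac25\,p(\eps),
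\end{equation}
for a constant $C>0$. The values $p(\eps)$ fill the interval $[-2C,2C]$.

\emph{Step 2: closing the curves.} At $w=(1,0)$ we have $\ell=0$ and
$dR-c\sigma=d\ell$. Hence, at the points with $w=(1,0)$ and $v=0$,
\[
 d\kappa(\partial_f,\cdot)=0,\qquad d\kappa(\partial_p,\cdot)=(1-f^2)\,d\ell .
\]
So we can change the value of $p$ along a characteristic curve: raise $f$ to
$1$, move $p$, and lower $f$ to $0$. The integral of $\kappa$ over this bridge
is zero. Let $\eps^+=(1,1,\dots)$. Follow $\ga_\eps$, then the bridge from
$p(\eps)$ to $p(\eps^+)$, then $\ga_{\eps^+}$ backwards. This is a closed
characteristic curve. Its signature $g(\eps)$ is continuous in $\eps$, and
$g(\eps^+)=1$. The integral of $\kappa$ over it is
$\frac25(p(\eps)-p(\eps^+))$.

\emph{Step 3: a one-parameter subgroup.} Let $\Gamma\subset F=F_D(\R^5)$ be the
group of signatures of closed characteristic curves based at $0$, and let
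$\Gamma^0$ be the arc component of $1$ in $\Gamma$. By Yamabe's theorem,
$\Gamma^0$ is a closed Lie subgroup of $F$.

If $p(\eps)=p(\eps')$, then
$g(\eps)g(\eps')^{-1}=S(\ga_\eps)S(\ga_{\eps'})^{-1}$ is the signature of a
closed characteristic curve in $\{f=0\}$. The dilations $(tw,tv,t^3p)$ multiply
$\kappa_0$ by $t^5$. They shrink this curve to a point through closed
characteristic curves, so $g(\eps)g(\eps')^{-1}\in\Gamma^0$. Therefore the coset
$\Gamma^0g(\eps)$ depends only on $p(\eps)$. It depends on it continuously,
because $\eps\mapsto p(\eps)$ is a continuous surjection of compact metric
spaces. Lift this path of cosets to a continuous path in $F$ through $1$. The
lift lies in $\Gamma$, hence in $\Gamma^0$. Thus $g(\eps)\in\Gamma^0$ for all
$\eps$.

The integral of $\kappa$ is a continuous homomorphism $\Gamma^0\to\R$, and it is
nontrivial by Step 2. Choose $Z$ in the Lie algebra of $\Gamma^0$ on which its
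differential equals $1$.
\end{proof}

\section{Polynomial relations along abnormal extremals}\label{REL}

In this section we study a class of covectors whose extremals satisfy as few
polynomial relations as possible. Fix $s\geq3$ and $m\geq2$. Let $U=\R^m$ have
coordinates $x_1,\dots,x_m$, and put $x_0=-(x_1+\dots+x_m)$. Let
\[
 E=U\times(\R^{s-1})^{m+1},\qquad G=F_s(E),
\]
where the additional coordinates are $a_k=(a_{k1},\dots,a_{k,s-1})$ for
$k=0,\dots,m$. We call $x_1,\dots,x_m$ and the $a_{kj}$ \emph{letters}, and we
use the same symbols for the corresponding basis vectors. Set
\[
 \Pi_k=a_{k1}\cdots a_{k,s-1},\qquad \Pi_{kj}=\partial\Pi_k/\partial a_{kj}.
\]
A \emph{regular zero} of $\Pi_k$ is a point $a_k$ with exactly one vanishing
coordinate.

\begin{defi}
A $1$-form on $E$ is \emph{admissible} if it has the form
\[
 \al=\al_0+\sum_{k=0}^m\Pi_k\,dx_k,
\]
where $\al_0$ is a linear combination of monomials
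$x_{i_1}\cdots x_{i_{s-1}}dx_{i_s}$ with distinct indices in $\{1,\dots,m\}$.
\end{defi}

A curve is characteristic for such a form if and only if
\begin{equation}\label{char}
 \sum_{k=0}^m\dot\Pi_k\,dx_k=-d\al_0(\dot x,\cdot)
 \qquad\text{and}\qquad \dot x_k\,\Pi_{kj}=0\quad\text{for all }k,j .
\end{equation}
Thus, while $x_k$ is at rest, the block $a_k$ can absorb a force in the direction
$dx_k$. In the rest of this section $\al$ is admissible, $\la=\la_\al$ and
$P_\xi=P^\la_\xi$. By homogeneity, $\la$ vanishes on the layers of degree less
than $s$.

\begin{prop}\label{relations}
A polynomial of degree at most $s-1$ that vanishes on $H_\la$ is equal to
$P_\xi$ for some $\xi\in E$.
\end{prop}

\begin{proof}
For a set $I$ of $s-2$ letters, let $G_I$ be the subgroup that they generate.
Every monomial of $\al$ involves $s$ distinct letters. Hence every curve in the
span of $I$ is characteristic, and $G_I\subset H_\la$. We use the following
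observation.

\smallskip
($*$) \emph{Let $\mathcal P$ be a set of monomials $\Pi_{kj}$. Let $\phi$ be a
polynomial of degree at most $s-2$ that, on every $G_I$, vanishes at the common
zeros of $\mathcal P$. Then $\phi$ is in the span of $\mathcal P$.}
\smallskip

Indeed, if $I$ is the set of letters of some $\Pi_{kj}\in\mathcal P$, then the
restriction of $\phi$ to $G_I$ is divisible by $\Pi_{kj}$, and so it is a
constant multiple of it. After subtracting these multiples, $\phi$ vanishes on
every $G_I$. An iterated integral of length at most $s-2$ involves at most $s-2$
letters, so $\phi=0$.

Now let $f$ be as in the statement. From a point of $G_I$ where $\Pi_{kj}=0$,
the line in the direction $a_{kj}$ is characteristic. By ($*$),
\[
 X_{a_{kj}}f=c_{kj}\Pi_{kj}
\]
for some constants $c_{kj}$. By \eqref{char}, every curve with $x=0$ and
$\Pi_0=\dots=\Pi_m$ is characteristic. Move all the $a_{kj}$ together from $0$
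to $1$, and then set $a_{kj}=e^t$ and $a_{kj'}=e^{-t}$. Since $f$ stays zero, we
find that $c_{kj}=c_k$ is independent of $j$ and that $\sum_kc_k=0$. So there is
$\xi\in U$ with $x_k(\xi)=c_k$ for all $k$. We have
$X_{a_{kj}}P_\xi=x_k(\xi)\Pi_{kj}$. Replacing $f$ by $f-P_\xi$, we may assume
that $X_{a_{kj}}f=0$ for all $k,j$.

For $i\neq l$ in $\{0,\dots,m\}$, let $\xi_{il}\in U$ be the vector with $x_i=1$,
$x_l=-1$, and $x_k=0$ otherwise. Take a point $g\in G_I$ at which all $\Pi_{ij}$
and $\Pi_{lj}$ vanish. All the $\Pi_k$ vanish at $g$. By an arbitrarily short
characteristic curve we can bring each $a_k$, $k\neq i,l$, to a regular zero of
$\Pi_k$. From there, move $x$ in the direction $\xi_{il}$ and keep $a_i,a_l$
fixed. The forms $dx_k$, $k\neq i,l$, span the annihilator of $\xi_{il}$ in
$U^*$. Hence we can satisfy \eqref{char} by moving the vanishing coordinate of
each such $a_k$. It follows that $X_{\xi_{il}}f=0$ at points arbitrarily close
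to $g$, and therefore at $g$. By ($*$), $X_{\xi_{il}}f$ is in the span of the
$\Pi_{ij}$ and $\Pi_{lj}$.

Consequently, for $\xi\in U$ we have $X_\xi f=\sum_{k,j}b_{kj}(\xi)\Pi_{kj}$,
where the linear form $b_{kj}$ vanishes on $\xi_{il}$ whenever $i,l\neq k$. These
vectors span $\ker x_k$, so $b_{kj}$ is a multiple of $x_k$. On the other hand,
$X_\xi P_{a_{kj}}=-x_k(\xi)\Pi_{kj}$ for $\xi\in U$, and $P_{a_{kj}}$ is killed
by the fields of the $a$-letters. Thus $f$ has the same horizontal derivatives as
a linear combination of the $P_{a_{kj}}$. Both vanish at $1$, so they are equal.
\end{proof}

\begin{corol}\label{corank}
If $\beta\in\g^*$ and $H_\la\subset Z_\beta$, then $\beta$ is a multiple of $\la$.
\end{corol}

\begin{proof}
By Proposition \ref{relations} there is a linear map $T:E\to E$ with
$P^\beta_\xi=P_{T\xi}$. By \eqref{der} and Lemma \ref{forms},
$d\al(\xi,T\xi)=X_\xi P^\beta_\xi=0$ at all points. The coefficient of
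$\Pi_{kj}$ in this identity gives
\[
 a_{kj}(\xi)\,x_k(T\xi)=x_k(\xi)\,a_{kj}(T\xi),\qquad\xi\in E .
\]
Hence $x_k\circ T=c_kx_k$ and $a_{kj}\circ T=c_ka_{kj}$ for some $c_k$. Up to a
factor, $\sum_kx_k=0$ is the only linear relation among $x_0,\dots,x_m$, so all
the $c_k$ are equal to one number $c$. Then $\beta-c\la$ vanishes on all the
vectors $\Ad_g\xi$, and these span $\g$.
\end{proof}

Let $\mathcal M$ be the set of the \emph{nondegenerate} quadratic forms on $E$ of
the type
\begin{equation}\label{hess}
 M(\xi)=\la\big(\Ad_g[\xi,[\xi,\zeta]]\big),\qquad g\in G,\ \zeta\in E .
\end{equation}
We regard them as symmetric maps $E\to E^*$. The set $\mathcal M$ is invariant
under multiplication by nonzero scalars.

\begin{lemma}\label{coupling}
Let $\phi,\psi\in E^*$ be nonzero, and suppose that $\psi$ vanishes on the
$a$-letters. Then $\phi(M^{-1}\psi)\neq0$ for some $M\in\mathcal M$.
\end{lemma}

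\begin{proof}
The form \eqref{hess} is $\partial_\xi(d\al(\xi,\zeta))$, evaluated at the
projection of $g$ to $E$. Choose $g$ with $x=0$ and all $a_{kj}=1$. The Hessian
of $\Pi_k$ at this point is $Q(b)=(\sum_jb_j)^2-\sum_jb_j^2$, which is
nondegenerate and indefinite. Fix the $U$-component of $\zeta$ so that all the
numbers $\eps_k=x_k(\zeta)$ are nonzero. Write its other components as
$2\eps_kb_k$, with $b_k\in\R^{s-1}$. Then, for $\xi=(x,a)$,
\[
 M(\xi)=\Sigma_b(x)+\sum_k\eps_k\,Q(a_k-x_kb_k),\qquad
 \Sigma_b(x)=M_0(x)-\sum_k\eps_kQ(b_k)\,x_k^2,
\]
where $M_0$ comes from $\al_0$ and does not depend on $b$. The form $M$ is
nondegenerate when $\Sigma_b$ is, and this holds for an open dense set of $b$.
In this case
\[
 \phi(M^{-1}\psi)=\Big(\phi_U+\sum_k\phi_k(b_k)\,x_k\Big)(\Sigma_b^{-1}\psi),
\]
where $\phi_U$ and $\phi_k$ are the components of $\phi$.

Suppose that this always vanishes. Changing the sign of one $b_k$ does not change
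$\Sigma_b$, so each summand vanishes separately. As $\phi\neq0$, there is a
nonzero $\theta\in U^*$, either $\phi_U$ or one of the $x_k$, such that
$\theta(\Sigma_b^{-1}\psi)=0$ whenever $\Sigma_b$ is invertible. Since $Q$ takes
all real values, $\Sigma_b$ can be any form $M_0+\sum_kt_kx_k^2$. Scaling the
$t_k$ to infinity, we get
\[
 \theta\Big(\Big(\sum_{k=0}^mt_kx_k^2\Big)^{-1}\psi\Big)=0
 \qquad\text{for }t_0\geq0,\quad t_1,\dots,t_m>0 .
\]
The derivative in $t_0$ at $t_0=0$ gives
$(\sum_{i=1}^m\theta_i/t_i)(\sum_{i=1}^m\psi_i/t_i)=0$ for all positive $t_i$.
This is impossible, because $\theta$ and $\psi$ are nonzero.
\end{proof}

\section{Abnormal extremals in free nilpotent groups}\label{FREE}

In this section we prove Theorem \ref{main1}. We keep the notation of Section
\ref{REL} and let $n=\dim G$.

\subsection{A family with many parameters}

\begin{prop}\label{family}
For a suitable $m$, there are an open set $\Omega\subset\R^d$ with $d>n$ and
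smooth maps $\omega\mapsto\al(\omega)$ and $\omega\mapsto g(\omega)\in G$ on
$\Omega$ such that:
\begin{itemize}
\item[i)] $\al(\omega)$ is admissible, and $g(\omega)\in H_{\la(\omega)}$, where
$\la(\omega)=\la_{\al(\omega)}$;
\item[ii)] the map $\omega\mapsto(g(\omega),\la(\omega))\in G\times\g^*$ is an
immersion.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the forms.} Let $q\in\R^N$, with $N$ large, and put
$L=q_1+\dots+q_N$. Let $u\in\R^5$ be the variable of the form $\kappa$. We first
rewrite $L\kappa$ using monomials of low degree.

The form $L\kappa$ is a linear combination of terms
$u_{i_1}\cdots u_{i_h}L\,du_j$ with $h\geq1$. For each term, introduce new
variables $y_l$ standing for the successive products
$u_{i_1},\ u_{i_1}u_{i_2},\ \dots,\ u_{i_1}\cdots u_{i_h}L$. They are defined by
equations $y_l=\phi_l$, where $\phi_l$ is $u_i$, $y_{l-1}u_i$ or $y_{l-1}L$. Let
$\chi'$ be obtained from $L\kappa$ by replacing each full product with its
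variable. With further variables $z_l$, set
\[
 \chi=\chi'+\sum_l(y_l-\phi_l)\,dz_l .
\]
Given a curve $(q,u)$, define $y$ by the equations $y_l=\phi_l$. Then choose
$\dot z$ so that the force of $\chi$ vanishes on all the $\partial/\partial y_l$.
This is a unitriangular linear system, so $\dot z$ is linear in $\dot u$ with
coefficients polynomial in $(q,u)$. The vectors $\partial/\partial y_l$ span a
complement to the tangent space of the graph $\{y_l=\phi_l\}$, and $\chi$
restricts to $L\kappa$ on this graph. Hence the force of $\chi$ along the lifted
curve equals that of $L\kappa$, namely
\begin{equation}\label{force}
 \dot L\,\kappa-\kappa(\dot u)\,dL+L\,d\kappa(\dot u,\cdot).
\end{equation}

Each monomial of $\chi$ involves $h=2$ or $h=3$ distinct variables, counting the
one in the differential. Multiply it by $\varrho_1\cdots\varrho_{s-h}$, where
$\varrho\in\R^{s-2}$ is a new variable, and call the resulting form $\hat\chi$.
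Let $U$ be the space of $x=(q,u,y,z,\varrho)$, so that $q_i=x_i$ and $m-N$ is
independent of $N$. Let $\mathcal B$ be the span of the forms
$q_{i_1}\cdots q_{i_{s-1}}dq_{i_s}$ with $i_1<\dots<i_s$. For $B\in\mathcal B$,
let $\al_B$ be the admissible form with $\al_0=B+\hat\chi$. We have
$\dim\mathcal B=\binom Ns$. The affine map $B\mapsto\la_{\al_B}$ is injective by
Lemma \ref{forms}, because $B\mapsto dB$ is injective.

\emph{Step 2: corrections.} All our curves begin with the same characteristic
arc. First $\varrho$ goes from $0$ to $(1,\dots,1)$. Then the blocks $a_k$ that
belong to the coordinates $q$ and $\varrho$ go from $0$ to $(1,\dots,1,0)$ along
a segment. Afterwards $\varrho$ stays fixed. The other blocks, including $a_0$,
remain at $0$ for all times, so the second condition in \eqref{char} does not
restrict $x_0,u,y,z$.

Suppose that we are at a point with $u=0$ and $y=0$. Suppose also that in each
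block belonging to $q$ or $\varrho$ one coordinate is designated, and that the
other coordinates of the block are nonzero. For $\varrho$, the designated
coordinate is always the last one. Keep $q$ fixed, let $u$ run along the
curve $c_\tau$ of Proposition \ref{kupka}, and let $y,z$ follow as in Step 1. By
\eqref{force}, the force of $\al_0$ is $-\kappa(\dot u)\,dL$ plus a combination
of the $d\varrho_j$. We satisfy \eqref{char} by moving the designated
coordinates. We call this characteristic curve a \emph{correction of size}
$\tau$. At its end we have again $u=0$ and $y=0$, and each of
$\Pi_1,\dots,\Pi_N$ has increased by $\tau$. For $\tau=0$ we take the constant
curve.

Along a correction, the increment of every coordinate is the integral over an
initial part of $c_\tau$ of a polynomial form in $u$. The coefficients of this
form are smooth functions of the initial point. Hence the signature of the
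correction is a linear combination of iterated integrals of $c_\tau$, of length
bounded by some $D$ independent of $\tau$. Apply Proposition \ref{kupka} with
this $D$. Since $S(c_\tau)=\exp(\tau Z)$, the signature of the correction is a
smooth function of $\tau$ and of the initial point.

\emph{Step 3: plans.} A \emph{plan} is a polygonal path in the variables
$(q_i,a_i)$, $i=1,\dots,N$, that starts at the end of the initial arc and
consists of finitely many \emph{stages}. In a stage only one pair $(q_i,a_i)$
moves, $\Pi_i$ vanishes, and $q_i$ moves only while $a_i=0$. At the beginning and
at the end of the stage, $a_i$ is a regular zero of $\Pi_i$.

For each $B$ we turn a plan into a characteristic curve of $\al_B$. Outside the
stages of index $i$, we designate the coordinate of $a_i$ that vanishes in the
plan, and we let $a_i$ differ from its planned position only in this coordinate.
Before a stage of index $i$, we perform a correction of size $-\Pi_i$. This puts
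$a_i$ in its planned position. Then we let $(q_i,a_i)$ follow the plan. Since
$y=0$, the force of $\al_0$ is $dB(\dot q,\cdot)$, which is a combination of the
$dq_k$ with $k\neq i$. We satisfy \eqref{char} by moving the designated
coordinates of these blocks.

By Step 2, the signature of the resulting curve depends smoothly on $B$ and on
the parameters of the plan. For $B=0$ all corrections are trivial, and the curve
is the plan itself.

\emph{Step 4: counting parameters.} Take letters $\xi_1,\dots,\xi_s$ from $s$
different pairs $(q_i,a_i)$, $i\leq N$. By preliminary stages, give the value
$1$ to each $a$-letter among them. Let $h_j(t)$ be the stage that increases
$\xi_j$ by $t$. If $\xi_j=q_i$, this stage includes moving $a_i$ to $0$ and back.
Follow the iterated commutator of the paths $h_1(t),h_2(1),\dots,h_s(1)$, and
then undo the preliminary stages. For $|t|<1$ this is a closed plan. Because the
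step is $s$, its signature is
\[
 \exp\big(t\,[\xi_1,[\xi_2,\dots,[\xi_{s-1},\xi_s]\dots]]\big).
\]

The algebra $\g$ is spanned by the iterated brackets of at most $s$ letters.
There are $O(N)$ letters, each pair $(q_i,a_i)$ contains $s$ of them, and only
$O(1)$ letters lie outside these pairs. So all but $O(N^{s-1})$ of the brackets
are of the type above. Choose linearly independent brackets $e_1,\dots,e_{n'}$ of
this type, with $n'\geq n-O(N^{s-1})$, and concatenate the corresponding plans.
Let $g(B,t)$, $t\in\R^{n'}$, be the signature of the curve given by Step 3,
including the initial arc. Then
\[
 g(0,t)=g(0,0)\exp(t_1e_1+\dots+t_{n'}e_{n'}).
\]
Hence $(B,t)\mapsto(g(B,t),\la_{\al_B})$ is an immersion near $(0,0)$. The number
of parameters is $d=\binom Ns+n'$, and this exceeds $n$ when $N$ is large.
\end{proof}

\subsection{Adding generators}

Let $\tilde G=F_s(E\oplus\R^J)$, and let $Y_1,\dots,Y_J$ be the new generators.
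We regard $G$ as a subgroup of $\tilde G$. For $\eta\in E^J$, let
$p_\eta:\tilde G\to G$ be the homomorphism that fixes $E$ and sends $Y_j$ to
$\eta_j$. We use the same symbol for its differential. For $\tilde g\in\tilde G$,
let
\[
 \Delta(\tilde g,\eta)=\big(\partial_\eta\,p_\eta(\tilde g)\big)\,
 p_\eta(\tilde g)^{-1}:E^J\to\g
\]
be the derivative in $\eta$, right-translated to the identity.

\begin{lemma}\label{lift}
Let $\la=\la_\al$, with $\al$ admissible. If $p_\eta(\tilde g)\in H_\la$ and
$\la\circ\Delta(\tilde g,\eta)=0$, then $\tilde g\in\Abn(\tilde G)$.
\end{lemma}

\begin{proof}
The automorphism $\Theta$ that fixes $E$ and sends $Y_j$ to $Y_j+\eta_j$
preserves $\Abn(\tilde G)$, and $p_{\eta+\eta'}=p_{\eta'}\circ\Theta$. So we may
assume that $\eta=0$. Write $\tilde g=\exp(W_1+W_2)\,g$ with $g\in H_\la$. Here
$W_1$ is in the span $\mathfrak k_1$ of the brackets containing exactly one $Y$,
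and $W_2$ is in the span $\mathfrak k_2$ of those containing at least two. The
second assumption says that $\la(p_{\eta'}W_1)=0$ for all $\eta'$.

Let $\mathfrak s\subset\mathfrak k_1$ be the span of the vectors $\Ad_hY_j$ with
$h\in H_\la$. Let $\phi$ be a linear form on $\mathfrak k_1$ vanishing on
$\mathfrak s$. By Proposition \ref{relations}, each polynomial
$h\mapsto\phi(\Ad_hY_j)$ on $G$ equals $P^\la_{\eta_j'}$ for some $\eta'_j\in E$.
The vectors $\Ad_hY_j$ with $h\in G$ span $\mathfrak k_1$, so
$\phi=\la\circ p_{\eta'}$ on $\mathfrak k_1$. It follows that $\mathfrak s$
contains $W_1$. It also contains the homogeneous elements of $\mathfrak k_1$ of
degree less than $s$, since $\la$ vanishes in these degrees. Hence the Lie
algebra generated by $\mathfrak s$ contains $\mathfrak k_2$.

By Yamabe's theorem, $\exp(W_1+W_2)$ is then a finite product of elements
$h\exp(tY_j)h^{-1}$ with $h\in H_\la$. To reach such an element, go to $h$ inside
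$Z_\la$, move along $Y_j$, and run the first control backwards. Concatenate these
curves with a curve that reaches $g$ inside $Z_\la$. We obtain a horizontal curve
from $1$ to $\tilde g$ whose image under $p_0$ stays in $Z_\la$. This curve lies
in $Z_{\la\circ p_0}$, and so it is abnormal by Theorem \ref{crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take the family of Proposition \ref{family}. Identify $G\times\g^*$ with $T^*G$
by right translations. Since $d>n$, the family is not isotropic. Hence the
pull-back $\la(dg\,g^{-1})$ of the Liouville form is nonzero at some point
$\omega_0$. Write $\la=\la(\omega_0)$ and $g_0=g(\omega_0)$. Let
\[
 D=dg\,g^{-1}:\R^d\to\g,\qquad \Lambda=d\la:\R^d\to\g^*
\]
be the differentials at $\omega_0$. Let $K=\ker D$, and let $K'\subset\g^*$ be
the annihilator of the image of $D$. Then $\dim K>\dim K'$ and $\la\notin K'$.
Moreover, $\Lambda$ is injective on $K$.

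\emph{Step 1: a bilinear form of full rank.} Let $\mathcal A$ be the linear span
of the maps $\Ad_h:E\to\g$ with $h\in H_\la$. Notice that $A^*\la=0$ for all
$A\in\mathcal A$. Let $\mathcal T$ be the set of the finite sums
\begin{equation}\label{T}
 T=\sum_{j=1}^JA_jM_j^{-1}A_j^*:\g^*\to\g,\qquad
 A_j\in\mathcal A,\quad M_j\in\mathcal M .
\end{equation}
It is a vector space. We claim that, for all nonzero $v\in K$ and $\beta\in K'$,
there is $T\in\mathcal T$ with $\beta(T\Lambda v)\neq0$.

The covector $\Lambda v$ is nonzero and comes from a form on $U$, because
admissible forms differ only in $\al_0$. By Lemma \ref{forms}, $P^{\Lambda v}_\xi$
is therefore zero when $\xi$ is an $a$-letter. In particular, $\Lambda v$ is not
a multiple of $\la$. Neither is $\beta$. By Corollary \ref{corank}, for a generic
$A\in\mathcal A$ both $\phi=A^*\beta$ and $\psi=A^*\Lambda v$ are nonzero. Also,
$\psi$ vanishes on the $a$-letters. The claim now follows from Lemma
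\ref{coupling}.

Choose $T\in\mathcal T$ so that the bilinear form $\beta(T\Lambda v)$ on
$K\times K'$ has maximal rank. If this rank were less than $\dim K'$, there would
be nonzero $v$ and $\beta$ in its left and right kernels. Adding a small multiple
of the operator given by the claim would then increase the rank. Hence
\begin{equation}\label{onto}
 D(\R^d)+T\Lambda(K)=\g .
\end{equation}
By adding terms with $A_j=0$, we can give $J$ in \eqref{T} any sufficiently large
value.

\emph{Step 2: the implicit function theorem.} Consider the map
\begin{gather*}
 \Phi:\tilde G\times E^J\times\Omega\to G\times(E^J)^*,\\
 \Phi(\tilde g,\eta,\omega)=
 \big(p_\eta(\tilde g)\,g(\omega)^{-1},\ \la(\omega)\circ\Delta(\tilde g,\eta)\big).
\end{gather*}
By Lemma \ref{lift}, $\Phi(\tilde g,\eta,\omega)=(1,0)$ implies
$\tilde g\in\Abn(\tilde G)$. It is thus enough to find one solution of this
equation at which the differential in $(\eta,\omega)$ is onto.

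Let $M_j$ be given by $g_j\in G$ and $\zeta_j\in E$ as in \eqref{hess}. Write
each $A_j$ as a linear combination of maps $\Ad_h$ with $h\in H_\la$, and let it
act on $Y_j$ by the same formula. For $\delta>0$, set
\[
 \tilde g_0=\exp\Big(\sum_{j=1}^J\big(\delta A_jY_j
 +\tfrac12\Ad_{g_j}[Y_j,[Y_j,\zeta_j]]\big)\Big)\,g_0 .
\]
Put $A\eta=\sum_jA_j\eta_j$ and $M=M_1\oplus\dots\oplus M_J$. Then
$p_\eta(\tilde g_0)=\exp(W(\eta))g_0$, where $W(\eta)=\delta A\eta+C(\eta)$, the
map $C$ is quadratic, and $\la(C(\eta))=\frac12M(\eta)$. The formula for the
differential of the exponential map gives
\[
 \Delta(\tilde g_0,\eta)\xi
 =\delta A\xi+dC_\eta(\xi)+\tfrac{\delta^2}2[A\eta,A\xi]+O(|\eta|^2).
\]
Since $A^*\la=0$, we have $\Phi(\tilde g_0,0,\omega_0)=(1,0)$. The differential
in $(\eta,\omega)$ at this point is
\[
 (\eta,v)\mapsto\big(\delta A\eta-Dv,\ (M+\delta^2M')\eta+\delta A^*\Lambda v\big),
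\]
where $M'$ is independent of $\delta$. For small $\delta$, the map
$M+\delta^2M'$ is invertible. The differential is then onto if and only if
\[
 D+\delta^2A(M+\delta^2M')^{-1}A^*\Lambda=D+\delta^2T\Lambda+O(\delta^4)
\]
maps $\R^d$ onto $\g$. Fix a complement of $K$ in $\R^d$, and rescale $K$ by
$\delta^{-2}$. As $\delta\to0$, the rescaled map converges to the map that equals
$T\Lambda$ on $K$ and $D$ on the complement. This limit is onto by \eqref{onto}.
So the differential is onto for small $\delta$, and $\Abn(\tilde G)$ contains a
neighborhood of $\tilde g_0$. The rank of $\tilde G$ is $\dim E+J$, which can be
any sufficiently large integer.
\end{proof}

\section{Abnormal extremals in stratified groups}\label{STRAT}

In this section we prove Theorem \ref{main2}. We use a linear space of forms
whose dimension is much larger than the number of conditions needed to reach a
given point. A suitable covector is then found by solving a homogeneous linear
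system.

\subsection{Construction of the group}

Let $h_1,\dots,h_N$ be the polynomials of degree less than $2N$ such that
$h_i(j)=\delta_{ij}$ and $h_i'(j)=0$ for $j=1,\dots,N$. On $\R^5\times\R^3$, with
coordinates $(u,t)$, consider the $N^3$ forms
\[
 \kappa_a=h_{a_1}(t_1)\,h_{a_2}(t_2)\,h_{a_3}(t_3)\,\kappa,
 \qquad a\in\{1,\dots,N\}^3 .
\]
Move $t$ from $0$ to $a$ inside $\{u=0\}$, let $u$ run along $c_\tau$, and move
$t$ back. This loop is characteristic for every $\kappa_b$, and the integral of
$\kappa_b$ over it is $\tau\delta_{ab}$. By concatenation, we obtain loops based
at $0$ that are characteristic for all the $\kappa_a$ and on which these forms
have arbitrarily prescribed integrals.

Let $\iota=(m_0,m_1,\dots)$ be the embedding of $\R^8$ whose components are the
monomials $t_i^pu^I$ with $i\leq3$, $p<2N$ and $|I|\leq5$, where $m_0=1$. There
are $O(N)$ of them. Write $\kappa=\sum_j\kappa^jdu_j$. Then
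\[
 \kappa_a=\sum_jh_{a_1}\cdot(h_{a_2}\kappa^j)\,d(h_{a_3}u_j)
 -\sum_jh_{a_1}\cdot(h_{a_2}\kappa^ju_j)\,dh_{a_3}.
\]
Hence $\kappa_a=\iota^*\al_a$ for a form $\al_a$ in the variables $m$ with
homogeneous quadratic coefficients. Write each monomial $m_i$ of degree at least
$2$ as a product $m_{i'}m_{i''}$ of two monomials of lower degree, and set
$Q_i(m)=m_0m_i-m_{i'}m_{i''}$. The image of $\iota$ is a graph, and $dm_0$ and the
$dQ_i$ form a frame of its conormal bundle.

Let $x=(m,n,w)\in\R^k$, where $n$ is a second copy of the variable $m$ and
$w\in\R^4$. Thus $k=O(N)$. Put $Q(w)=w_1w_2+w_3w_4$. Let $\mathcal R$ be the set
of the $O(N)$ polynomials
\[
 Q_i(m)-Q_i(n),\qquad m_0n_i-m_in_0\quad(i\geq1),\qquad m_0^2-n_0^2+Q(w)-1,
\]
and let $X\subset\R^k$ be their common zero set. The last two types of
polynomials show that
\begin{equation}\label{inj}
 \partial_\xi R\equiv0\text{ for all }R\in\mathcal R
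 \quad\Longrightarrow\quad\xi=0 .
\end{equation}
The set $X$ contains $\iota(\R^8)\times\{0\}\times\{0\}$, and in particular the
point $o=(\iota(0),0,0)$. It also contains
\[
 X'=\{(m,n,w): n=\pm m,\ Q(w)=1\}.
\]

The set $X'$ affinely spans $\R^k$, and $X'-X'=\R^k$. The second claim is clear
for the variables $(m,n)$. For a given difference $\delta\in\R^4$, take the points
$w'\pm\delta/2$, where $w'$ is $Q$-orthogonal to $\delta$ and
$Q(w')=1-Q(\delta)/4$. Such a $w'$ exists because $Q$ has signature $(2,2)$.

Each point $(m,n,w)\in X'$ is joined to $o$ inside $X$ by a \emph{standard path}.
It consists of the arc $(\cos\theta\,\iota(0),0,\sin\theta\,w)$,
$0\leq\theta\leq\pi/2$, followed by the segment from $(0,0,w)$ to $(m,n,w)$.

Let $V$ be the space of the variables $x$ and $z_{a,R}$, where
$a\in\{1,\dots,N\}^3$ and $R\in\mathcal R$. Define
\[
 \Phi_a=\al_a+\sum_{R\in\mathcal R}R(x)\,dz_{a,R}.
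\]
Let $\mathcal W$ be the span of the constant $1$-forms, the $\Phi_a$, and the
derivatives $\partial_\xi\Phi_a$ with $\xi\in\R^k$. This space is invariant under
the translations and the dilations of $V$. Let $\Gamma\subset F_3(V)$ be the set
of signatures of curves on which all forms in $\mathcal W$ have zero integral.
These curves are closed. By the two invariances, $\Gamma$ is a closed normal
subgroup that is stable under dilations and contained in the commutator subgroup.
Therefore
\[
 G=F_3(V)/\Gamma
\]
is a Carnot group with first layer $V$ and step at most $3$. Two curves in $V$
with the same initial point determine the same point of $G$ if all forms in
$\mathcal W$ have the same integrals on them.

If a curve is characteristic for a nonclosed form in $\mathcal W$, then it
determines an abnormal extremal of $G$. Indeed, after a translation and the
subtraction of a constant form, Lemma \ref{forms} gives a nonzero covector. This
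covector vanishes on the Lie algebra of $\Gamma$, and Theorem \ref{crit} applies.

\subsection{Reaching every point}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $g\in G$, and represent it by a curve $c$ in $V$. After a translation, the
$x$-component of $c$ goes from a point $x^-\in X'$ to a point $x^+\in X'$. Fix
also affinely independent points $x^0,\dots,x^k\in X'$.

\emph{Step 1: a reference curve.} Let $c_*$ start at the initial point of $c$,
go to $o$ by the standard path, run along a loop in
$\iota(\R^8)\times\{0\}\times\{0\}$, and go to $x^+$ by the standard path. Keep
$z$ constant on the standard paths. Choose the loop characteristic for all the
$\kappa_a$, and such that
\[
 \int_{c_*}\Phi_a=\int_c\Phi_a\qquad\text{for all }a .
\]
This is possible because $\Phi_a=\al_a$ on $X$, whatever the motion of $z$. Along
the loop, the force of $\al_a$ is conormal to $\iota(\R^8)$. It is therefore equal
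to $\sum_R\dot z_{a,R}\,dR$ for suitable bounded functions $\dot z_{a,R}$. With
this motion of $z$, the loop is characteristic for every $\Phi_a$. The linear
form
\[
 \Delta(\beta)=\int_c\beta-\int_{c_*}\beta,\qquad\beta\in\mathcal W,
\]
vanishes on the $dx_i$ and on the $\Phi_a$.

\emph{Step 2: the covector.} For $\mu\in\R^{N^3}$, put $\Phi_\mu=\sum_a\mu_a\Phi_a$.
We impose the following linear conditions on $\mu$:
\begin{itemize}
\item[i)] $\Delta(\partial_\xi\Phi_\mu)=0$ for all $\xi\in\R^k$;
\item[ii)] $\Delta(\sum_a\mu_a\,dz_{a,R})=0$ for all $R\in\mathcal R$;
\item[iii)] the standard paths to $x^\pm,x^0,\dots,x^k$, with $z$ constant, are
characteristic for $\Phi_\mu$.
\end{itemize}
On a standard path, the force of $\Phi_\mu$ is that of $\sum_a\mu_a\al_a$. It is a
trigonometric polynomial of degree at most $2$ on the arc, and an affine function
on the segment. So iii) consists of at most $7k(k+3)$ equations. In total there
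are $O(N^2)$ equations, with a bound independent of $g$. If $N$ was chosen large
enough, there is a solution $\mu\neq0$. The form $\Phi_\mu$ is not closed, and
$c_*$ is characteristic for it.

\emph{Step 3: the remaining coordinates.} Go from $o$ to one of the points $x^j$
by the standard path. Translate $z$ by a vector $\zeta$ such that
$\sum_a\mu_a\zeta_{a,R}=0$ for all $R$, and return to $o$. This excursion is
characteristic for $\Phi_\mu$. The coefficients of the forms in $\mathcal W$ do
not depend on $z$, so the integral of $\beta\in\mathcal W$ over the excursion is
$\beta_{x^j}(\zeta)$.

Suppose that
\[
 \beta=\sum_a(c_a\Phi_a+\partial_{\xi_a}\Phi_a)+\sum_{a,R}b_{a,R}\,dz_{a,R}
 +\sum_ib_i\,dx_i
\]
has zero integral over all excursions. Let $\nu$ be orthogonal to $\mu$, and put
$\xi=\sum_a\nu_a\xi_a$. Since $R(x^j)=0$, we get
\[
 \partial_\xi R(x^j)+\sum_a\nu_ab_{a,R}=0\qquad\text{for all }j\text{ and }R .
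\]
The function $\partial_\xi R$ is linear, and the points $x^j$ affinely span
$\R^k$. Hence $\partial_\xi R\equiv0$ and $\sum_a\nu_ab_{a,R}=0$. By \eqref{inj},
$\xi=0$. As $\nu$ is arbitrary, we have $\xi_a=\mu_a\xi'$ and $b_{a,R}=\mu_ab_R$
for some $\xi'$ and $b_R$. By Step 1 and conditions i) and ii), it follows that
$\Delta(\beta)=0$.

By duality, $\Delta$ is the sum of the integrals over finitely many excursions.
Insert these excursions into $c_*$ at $o$. The resulting curve is characteristic
for $\Phi_\mu$ and has the same integrals as $c$ for all forms in $\mathcal W$.
It determines an abnormal extremal ending at $g$. Thus $\Abn(G)=G$. The step of
$G$ is exactly $3$, since the abnormal set has measure zero in lower step
\cite{AGL,LMOPV}.
\end{proof}

\subsection{Applications}

\begin{corol}
For an integer $s\geq1$, the following statements are equivalent:
\begin{itemize}
\item[A)] $s\leq2$.
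\item[B)] The abnormal set has measure zero in every free nilpotent Lie group of
step $s$.
\item[C)] The end-point mapping of every Carnot group of step $s$ has a regular
value.
\end{itemize}
\end{corol}

\begin{proof}
Statement A) implies B) and C) by \cite{AGL,LMOPV}. For $s\geq3$, B) fails by
Theorem \ref{main1}. Let $G$ be as in Theorem \ref{main2}, and let $G'$ be any
Carnot group of step $s\geq3$. A horizontal curve in $G\times G'$ is abnormal as
soon as its first component is abnormal. Hence $\Abn(G\times G')=G\times G'$, and
C) fails.
\end{proof}

\begin{remark}
In exponential coordinates, the left-invariant vector fields of a Carnot group
are polynomial. So Theorem \ref{main2} also disproves the Sard conjecture for
real analytic distributions, even for equiregular polynomial ones. Moreover,
groups of step $3$ are metabelian. Therefore the assumption on the rank cannot be
removed from the Sard theorem of \cite{LLNPR}.
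\end{remark}

\end{document}
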